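\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\e{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Number-on-forehead separations]{Explicit separations between randomized and deterministic number-on-forehead communication for every number of players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kelley, Lovett and Meka constructed a three-player function with constant randomized number-on-forehead complexity and deterministic complexity $n^{\Omega(1)}$. We prove such a separation for every fixed number of players. The lower bound also holds for nondeterministic protocols. The main ingredient is a Kelley--Meka type counting lemma for sparse hypergraphs of arbitrary uniformity. We combine it with a regularization procedure that works by induction on lower-arity objects and has quasipolynomial bounds.
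\end{abstract}

\maketitle

\section{Introduction}

The number-on-forehead model of Chandra, Furst and Lipton \cite{CFL} links communication complexity with circuit lower bounds and Ramsey theory. There are $k$ players, who wish to evaluate a function $F:X_1\times\dots\times X_k\to\{0,1\}$ at a point $(x_1,\dots,x_k)$. Player $i$ sees every coordinate except $x_i$. The players broadcast bits until the transcript determines the answer, and the cost is the number of bits sent in the worst case.

A set $C\subseteq X_1\times\dots\times X_k$ is a \emph{cylinder intersection} if $C=C_1\cap\dots\cap C_k$, where membership in $C_i$ does not depend on $x_i$. The inputs that produce a given transcript of a deterministic protocol form such a set. Deterministic complexity is therefore at least the \emph{nondeterministic complexity}
$$
\mathsf N(F):=\log_2\min\{t: F^{-1}(1)\text{ is a union of $t$ cylinder intersections}\}.
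$$

A basic question is how much shared randomness can save. Suppose each coordinate has $n$ bits. For two players, equality has constant randomized complexity and linear deterministic complexity. Beame, David, Pitassi and Woelfel \cite{BDPW} showed by counting that a gap of this size exists for every fixed $k$. For explicit functions they obtained a gap of $O(1)$ against $\Omega(\log n)$. The difficulty is that the main source of strong lower bounds, the discrepancy method of Babai, Nisan and Szegedy \cite{BNS}, also bounds randomized protocols. For three players this was overcome using the ideas of Kelley and Meka \cite{KM} on arithmetic progressions.

\begin{theorem}[Kelley--Lovett--Meka \cite{KLM}]\label{thm:klm}
There are explicit functions $F:(\{0,1\}^n)^3\to\{0,1\}$ with public-coin randomized complexity $O(1)$ and $\mathsf N(F)=\Omega(n^{1/3})$.
\end{theorem}

Kelley and Lyu \cite{KL} raised the exponent to $1/2$. Both proofs count triangles in sparse graphs. With $k$ players one must count simplices in sparse $(k-1)$-uniform hypergraphs instead. For $k\geq4$, strong explicit separations are known for one-way protocols \cite{YZ}. For unrestricted protocols, the best earlier bound known to us is the logarithmic one of \cite{BDPW}.

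We extend Theorem \ref{thm:klm} to all $k$. Throughout the paper, let
$$
K=(5\cdot2^k)^{2^k}.
$$
Put $d=2^{k+1}$ and $q=2^{\lfloor n/d\rfloor}$. Read an $n$-bit string as a vector in $\F_q^d$, ignoring any leftover bits, and define
$$
F_{k,n}(x_1,\dots,x_k)=1\quad\Longleftrightarrow\quad\sum_{t=1}^d(x_{1,t}+x_{2,t})\,x_{3,t}\cdots x_{k,t}=0.
$$

\begin{theorem}\label{thm:main}
Fix $k\geq3$. The function $F_{k,n}$ has a public-coin protocol that sends three bits and errs with probability at most $1/4$, while
$$
\mathsf N(F_{k,n})=\Omega_k(n^{1/K}).
$$
In particular, every deterministic protocol for $F_{k,n}$ sends $\Omega_k(n^{1/K})$ bits.
\end{theorem}

The lower bound uses only that $F_{k,n}^{-1}(1)$ is sparse and pseudorandom (see Theorem \ref{thm:cyl}). Its main ingredient is a counting lemma, whose simplest form is the following. The case $r=2$ is due to Kelley, Lovett and Meka \cite{KLM} for triangles and to Filmus, Hatami, Hosseini and Kelman \cite{FHHK} for general graphs, with better exponents and slightly different hypotheses.

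\begin{theorem}\label{thm:hyper}
For all $2\leq r<k$ and $\delta>0$ there are $\e,L_0>0$ with the following property. Let $L\geq L_0$, let $H$ be an $r$-uniform hypergraph on $\{1,\dots,k\}$, and for each edge $S$ of $H$ let $E_S\subseteq X_S:=\prod_{i\in S}X_i$ have density $\alpha_S\geq e^{-L}$. Suppose that
$$
|E_S\cap C|\leq(1+\e)\alpha_S|C|
$$
for every edge $S$ and every cylinder intersection $C\subseteq X_S$ of density at least $\exp(-L^K)$. Then the proportion of $x\in X_1\times\dots\times X_k$ with $x_S\in E_S$ for all edges $S$ is $(1\pm\delta)\prod_S\alpha_S$.
\end{theorem}

We have not tried to optimize $K$. Our argument does not give an explicit function matching the linear gap of \cite{BDPW}, and this is the main question it leaves.

\subsection{Related work and sources of the method}
Our plan loosely resembles Terry's proof \cite{Terry} that $3$-graphs of bounded slicewise VC-dimension have small homogeneous partitions (the bound was later improved in \cite{GSW}). Terry avoids the hypergraph regularity lemma by reading off a decomposition of the pairs from the slices of the hypergraph, and then treating its pieces with an efficient structure theorem of lower arity. Our division of the work is similar. The slices of our weights are functions of lower arity, and we regularize them using the lower-arity case of our own theorem. A density increment takes the place of the VC-dimension hypothesis. No result of \cite{Terry} is used directly.

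From \cite{KLM} we take the idea of passing to a structured set on which a cylinder intersection is as dense as possible, and then counting with its marginals. Lemma \ref{lem:config} is a version of the sifting argument of \cite{KM,KLM}. Giving lower-arity objects finer parameters is standard in hypergraph regularity \cite{Gowers}.

There are two new steps. Lemma \ref{lem:key} replaces the spectral positivity argument of \cite{KM,KLM} by an inequality valid in every uniformity. Proposition \ref{prop:reg} regularizes the lower-arity structure with only polynomial losses in the exponent.

\subsection{Notation}
Fix $k\geq3$ and nonempty finite sets $X_1,\dots,X_k$. Write $[k]=\{1,\dots,k\}$ and $X=X_{[k]}$. Functions on $X_S$ are also regarded as functions on $X$. Expectations are uniform, $\log$ is the natural logarithm, and empty products equal $1$. The \emph{oscillation} of a positive function $f$ is
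$$
\osc(f)=\log(\max f/\min f).
$$
It is subadditive under products, and fixing variables does not increase it. No constant in the paper depends on the sets $X_i$.

\section{Preliminaries}

We define regular systems of weights in Subsection \ref{ss:systems} and prove upper bounds for their counts in Subsection \ref{ss:config}.

\subsection{Scales and regular systems}\label{ss:systems}

Let $m=2^k-2$, and list the nonempty proper subsets of $[k]$ as $S_1,\dots,S_m$ in nondecreasing order of size. Given an even integer $M$, set
$$
M_{m+1}=M\quad\text{and}\quad M_i=M_{i+1}^{5m}\quad(0\leq i\leq m).
$$
For $S=S_i$, write $M_S=M_i$, $N_S=M_{i+1}$ and $c_S=m+1-i$. Thus
\begin{equation}\label{eq:scales}
M_S\leq N_T\quad\text{whenever }|S|>|T|.
\end{equation}
\emph{We always assume that $M$ is sufficiently large in terms of $k$ and the accuracy parameters $\e,\e',\delta\in(0,1)$ in use.} In the applications, $L$ is large and $M$ is the least even integer with $M\geq2L$. Then $M\leq L^2$, so
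\begin{equation}\label{eq:M0}
M_0\leq L^{2(5m)^{m+1}}\leq L^K.
\end{equation}

\begin{definition}
A \emph{complex} is a family $\Delta\subseteq\{S_1,\dots,S_m\}$ closed under taking nonempty subsets. Its members are called \emph{faces}. A \emph{system} on $\Delta$ is a family $\nu=(\nu_S)_{S\in\Delta}$ of functions $\nu_S:X_S\to(0,\infty)$. It is \emph{bounded} if $\osc(\nu_S)\leq M_S$ for all $S\in\Delta$. We write
$$
\bar\nu=\prod_{S\in\Delta}\nu_S,\qquad \nu_{<S}=\prod_{\emptyset\neq T\subsetneq S}\nu_T,\qquad \av{\sigma}{\nu}=\frac{\E[\sigma\bar\nu]}{\E\bar\nu}.
$$
Two systems on the same complex are multiplied face by face.
\end{definition}

\begin{definition}\label{def:regular}
A \emph{test function for $S$} is a product $\phi=\prod_{\emptyset\neq T\subsetneq S}\phi_T$, where $\phi_T:X_T\to(0,\infty)$ and $\osc(\phi_T)\leq c_SN_T^{2m+2}$. A system $\nu$ on $\Delta$ is \emph{$\e$-regular} if it is bounded and each $S\in\Delta$ satisfies:
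\begin{enumerate}[(a)]
\item $\E[\nu_S\nu_{<S}\phi]\leq e^{\e}\,\E[\nu_{<S}\phi]$ for every test function $\phi$ for $S$;
\item $\E[\nu_S\nu_{<S}]\geq e^{-\e}$.
\end{enumerate}
\end{definition}

Conditions (a) and (b) at $S$ involve only $S$ and its subsets. In particular, regularity passes to subcomplexes. Taking $\phi=1$ in (a) gives $\min\nu_S\leq e^\e$, so an $\e$-regular system satisfies
\begin{equation}\label{eq:sup}
\nu_S\leq e^{2M_S}.
\end{equation}

\subsection{Configurations}\label{ss:config}

A \emph{configuration} over $\Delta$ consists of finitely many vertices, each with a \emph{type} in $[k]$, and a family $\Gamma$ of nonempty vertex sets, again called faces. We require that $\Gamma$ is closed under taking nonempty subsets. We also require that the vertices of each face have distinct types, and that these types form a member of $\Delta$, called the type of the face. The \emph{degree} of a face is the number of faces strictly containing it.

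Give each vertex of type $i$ an independent uniform variable in $X_i$. For any set $\Gamma$ of faces, let $\nu(\Gamma)$ be the product, over its faces, of the weight of the appropriate type evaluated at the variables of that face. Each face is used once.

\begin{lemma}\label{lem:config}
Let $\nu$ be $\e$-regular on $\Delta$. Let $\Gamma$ be a configuration over $\Delta$ in which each face of type $T$ has degree at most $N_T^{2m+1}$. Then $\E\,\nu(\Gamma)\leq e^{\e|\Gamma|}$. In particular, $\E\bar\nu\leq e^{m\e}$.
\end{lemma}

\begin{proof}
Choose a face $A$ of maximum size, say of type $S$, and fix all variables outside $A$. The faces contained in $A$ contribute $\nu_S\nu_{<S}$, and the faces disjoint from $A$ contribute a positive constant.

Any other face meets $A$ in a face of some type $T\subsetneq S$, and strictly contains that intersection. By \eqref{eq:scales}, the resulting slice of its weight is a function on $X_T$ with oscillation at most $N_T$. For each $T$ there are at most $N_T^{2m+1}$ such slices, so the product of all the slices is a test function for $S$.

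Apply (a) and average over the fixed variables. This gives $\E\,\nu(\Gamma)\leq e^\e\,\E\,\nu(\Gamma\setminus\{A\})$, and the lemma follows by induction.
\end{proof}

Our weights must be positive, so we will add a small constant to functions that vanish somewhere. The next lemma removes it again.

\begin{lemma}\label{lem:floor}
Let $\nu$ be $\e$-regular on $\Delta$, where $e^{m\e}\leq2$. Let $\mathcal M$ be a set of maximal faces, and suppose $\nu_S=u_S+\tau$ for $S\in\mathcal M$, where $u_S\geq0$ and $\tau>0$. Replacing $\nu_S$ by $u_S$ for all $S\in\mathcal M$ decreases $\E\bar\nu$ by at most $2m\tau$.
\end{lemma}

\begin{proof}
By telescoping, the product decreases pointwise by at most $\tau\sum_{S\in\mathcal M}\prod_{T\in\Delta\setminus\{S\}}\nu_T$. Each $\Delta\setminus\{S\}$ is a complex, so Lemma \ref{lem:config} applies.
\end{proof}

\section{A counting lemma for regular systems}\label{sec:count}

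In this section we show that the upper bound on $\E\bar\nu$ in Lemma \ref{lem:config} is nearly attained.

\begin{proposition}\label{prop:count}
For every $\delta\in(0,1)$ there is $\e=\e(k,\delta)>0$ such that, for $M$ sufficiently large, every $\e$-regular system $\nu$ satisfies $\E\bar\nu\geq1-\delta$.
\end{proposition}

For $t\geq0$, define the vector $\psi(t)=(1,t)/\sqrt2\in\mathbb R^2$. We will pair $\psi(f)$ with a reflection of $\psi(g)$, where $f$ and $g$ are two of the weights. For a suitable reflection, the product $fg$ occurs in this pairing with a negative sign, so a count that is too small makes the pairing too large. The Cauchy--Schwarz inequality removes the reflection and leaves only the expressions
\begin{equation}\label{eq:diag}
\psi(t)\cdot\psi(t')=\frac{1+tt'}{2}.
\end{equation}
Their coefficients are nonnegative, so the upper bounds of Lemma \ref{lem:config} control them.

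\begin{lemma}\label{lem:key}
Let $\nu$ be $\e$-regular on $\Delta$, let $S,S'$ be distinct maximal faces, and let $\pi$ be the restriction of $\nu$ to $\Delta\setminus\{S,S'\}$. Let $O$ be an orthogonal $2\times2$ matrix, and put $h=\psi(\nu_S)\cdot O\psi(\nu_{S'})$. Then
$$
|\E[\bar\pi h]|\leq e^{2m^2\e}.
$$
\end{lemma}

\begin{proof}
Choose $a\in S\setminus S'$ and $b\in S'\setminus S$. Let $U_1,\dots,U_r$ be the faces of $\Delta$ containing both $a$ and $b$, in nonincreasing order of size; possibly $r=0$. By maximality, no $U_i$ contains $S$ or $S'$. We will remove the $U_i$ one at a time by H\"older's inequality, and then separate $a$ from $b$.

Set $Q_i=M_{U_i}^2$, which is even. For $0\leq l\leq r$, let $\Omega_l=[Q_1]\times\dots\times[Q_l]$ and $P_l=|\Omega_l|$, so that $P_0=1$. The \emph{cell} indexed by $\omega\in\Omega_l$ has one vertex of each type $v\in[k]$, namely
$$
\big(v,\ (\omega_i: i\leq l,\ v\notin U_i)\big).
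$$
Different cells may share vertices. Write $x^\omega\in X$ for the tuple of variables of this cell.

The family $\Delta\setminus\{S,S',U_1,\dots,U_l\}$ is a complex. Let $\Gamma_l$ be the configuration consisting of all subsets of cells whose types lie in this complex, and define
$$
Z_l=\E\Big[\nu(\Gamma_l)\prod_{\omega\in\Omega_l}h(x^\omega)\Big].
$$
Then $Z_0=\E[\bar\pi h]$.

\medskip
\noindent\emph{Removing $U_l$.} Let $1\leq l\leq r$. Let $\Gamma'$ consist of the faces of $\Gamma_{l-1}$ whose types are contained in $U_l$. Obtain $\Gamma''$ from $\Gamma'$ by deleting the faces of type $U_l$. Let $W$ be the average of
$$
\nu(\Gamma_{l-1}\setminus\Gamma')\prod_{\omega\in\Omega_{l-1}}h(x^\omega)
$$
over the variables with types outside $U_l$. Passing from $\Omega_{l-1}$ to $\Omega_l$ makes $Q_l$ independent copies of exactly these variables. Hence
$$
Z_{l-1}=\E[\nu(\Gamma')W]\quad\text{and}\quad Z_l=\E[\nu(\Gamma'')W^{Q_l}]\geq0.
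$$
There are at most $P_{l-1}$ faces of type $U_l$ in $\Gamma'$. Since $W^{Q_l}\geq0$, H\"older's inequality and \eqref{eq:sup} give
\begin{align*}
|Z_{l-1}|^{Q_l}&\leq\big(\E\,\nu(\Gamma')\big)^{Q_l-1}\,\E[\nu(\Gamma')W^{Q_l}]\\
&\leq\big(\E\,\nu(\Gamma')\big)^{Q_l-1}\,e^{2M_{U_l}P_{l-1}}Z_l.
\end{align*}

Suppose a face of $\Gamma'$ of type $T$ has positive degree. Then $|T|<|U_l|\leq|U_i|$ for all $i\leq l$. By \eqref{eq:scales}, its degree is at most $mP_{l-1}\leq mN_T^{2m}$. So Lemma \ref{lem:config} gives $\E\,\nu(\Gamma')\leq e^{m\e P_{l-1}}$. Since $2M_{U_l}/Q_l\leq\e$, taking $P_l$-th roots yields
\begin{equation}\label{eq:holder}
|Z_{l-1}|^{1/P_{l-1}}\leq e^{(m+1)\e}\,|Z_l|^{1/P_l}.
\end{equation}

\medskip
\noindent\emph{Separating $a$ from $b$.} No face of $\Gamma_r$ has vertices of both types $a$ and $b$. Partition $\Gamma_r$ into the set $\Gamma^a$ of faces using type $a$, the set $\Gamma^b$ of faces using type $b$, and the remainder $\Gamma^0$. Let $\E_a$ and $\E_b$ denote averaging over all variables of the indicated type, and put
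$$
A=\E_a\Big[\nu(\Gamma^a)\bigotimes_{\omega\in\Omega_r}\psi(\nu_S(x^\omega))\Big],\qquad
B=\E_b\Big[\nu(\Gamma^b)\bigotimes_{\omega\in\Omega_r}\psi(\nu_{S'}(x^\omega))\Big].
$$
As $b\notin S$ and $a\notin S'$, these vectors depend only on variables of the other types, and
$$
Z_r=\E\big[\nu(\Gamma^0)\,A\cdot O^{\otimes P_r}B\big].
$$
The matrix $O^{\otimes P_r}$ is orthogonal, so
\begin{equation}\label{eq:cs}
|Z_r|^2\leq\E\big[\nu(\Gamma^0)\|A\|^2\big]\ \E\big[\nu(\Gamma^0)\|B\|^2\big].
\end{equation}

Expand $\|A\|^2$ using a second copy of each vertex of type $a$, and apply \eqref{eq:diag}. The first factor in \eqref{eq:cs} becomes
$$
2^{-P_r}\sum_{I\subseteq\Omega_r}\E\,\nu(\Lambda_I).
$$
Here $\Lambda_I$ consists of $\Gamma^0$, both copies of $\Gamma^a$, and both copies of the face of type $S$ in each cell $\omega\in I$. No weight is repeated: since $S\not\subseteq U_i$ for all $i$, distinct cells have distinct faces of type $S$. Every nonempty proper subset of such a face is present, so $\Lambda_I$ is a configuration. It has at most $2mP_r$ faces.

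Consider a face of $\Lambda_I$ of type $T$, so that $b\notin T$. It determines the coordinate $\omega_i$ of any cell containing it, unless $T\subseteq U_i$. In that case $|U_i|>|T|$, because $b\in U_i$, and so $Q_i\leq N_T^2$. The degree of the face is therefore at most $2mN_T^{2m}\leq N_T^{2m+1}$.

By Lemma \ref{lem:config}, the first factor in \eqref{eq:cs} is at most $e^{2m\e P_r}$. The same holds for the second factor by symmetry. Thus $|Z_r|^{1/P_r}\leq e^{2m\e}$. Together with \eqref{eq:holder} and $r\leq m$, this gives $|Z_0|\leq e^{(m^2+3m)\e}\leq e^{2m^2\e}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
We use induction on the number of faces, which is at most $m$, proving the statement for all $\delta$ at each stage. The empty complex is trivial. If there is just one maximal face, the conclusion follows from condition (b).

Otherwise, take $S,S',\pi$ as in Lemma \ref{lem:key}, and write $f=\nu_S$ and $g=\nu_{S'}$. Let $\delta'=\delta^2/40$. If $\e$ is small enough, the induction hypothesis shows that $\E\bar\pi$, $\E[\bar\pi f]$ and $\E[\bar\pi g]$ are all at least $1-\delta'$. Set
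$$
s=\frac\delta2,\qquad c=\sqrt{1-s^2}\geq1-\frac35s^2,\qquad O=\begin{pmatrix}s&c\\c&-s\end{pmatrix}.
$$
For this matrix,
$$
h=\frac s2(1-fg)+\frac c2(f+g).
$$
If $\E\bar\nu=\E[\bar\pi fg]<1-\delta$, then
$$
\E[\bar\pi h]\geq\frac s2(\delta-\delta')+c(1-\delta')\geq s^2+c-2\delta'\geq1+\frac{\delta^2}{20}.
$$
For sufficiently small $\e$, this contradicts Lemma \ref{lem:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
Choose $M$ as in \eqref{eq:M0}, and let $\Delta$ be the complex generated by the edges of $H$. For an edge $S$, put $u_S=1_{E_S}/\alpha_S$ and $\nu_S=u_S+\e$. Give all other faces weight $1$. This system is bounded, since $L+\log(2/\e)\leq M$.

For an edge $S$ and any cylinder intersection $C\subseteq X_S$, of any density, the hypothesis gives
$$
\E[u_S1_C]\leq(1+\e)\E1_C+e^{L-M_0}.
$$
Let $\phi$ be a test function for $S$, scaled so that each factor has maximum $1$. Then $\E\phi\geq e^{-mM_1}$. Moreover, $\phi$ is the average of the indicators of the cylinder intersections $\bigcap_T\{\phi_T\geq\theta_T\}$, where the $\theta_T$ are independent and uniform in $[0,1]$. Hence $\E[\nu_S\phi]\leq(1+3\e)\E\phi$.

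The other conditions of Definition \ref{def:regular} are immediate, so $\nu$ is $3\e$-regular. For small $\e$, Proposition \ref{prop:count} and Lemmas \ref{lem:config} and \ref{lem:floor} give $\E\prod_Su_S=1\pm\delta$.
\end{proof}

\section{Proof of the Main Theorem}

We deduce Theorem \ref{thm:main} from a general statement about cylinder intersections.

\begin{definition}\label{def:pseudo}
A function $D:X\to[0,\infty)$ is \emph{$\gamma$-pseudorandom} if
$$
\Big|\E\Big[(D-1)\,f\prod_{1\leq|T|\leq k-2}f_T\Big]\Big|\leq\gamma
$$
whenever $f:X\to[0,1]$ depends on at most $k-1$ coordinates and $f_T:X_T\to[0,1]$.
\end{definition}

\begin{theorem}\label{thm:cyl}
For every $k\geq3$ there is $L_0$ such that the following holds for $L\geq L_0$. If $D$ is $\exp(-L^K)$-pseudorandom and $C\subseteq X$ is a cylinder intersection with $\E[D1_C]\geq e^{-L}$, then
$$
\E1_C\geq\exp(-L^K).
$$
\end{theorem}

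The next lemma follows from a standard character sum estimate, which is given in the appendix.

\begin{lemma}\label{lem:explicit}
If $q\geq k^2$, then $qF_{k,n}$ is $q^{-1}$-pseudorandom on $(\F_q^d)^k$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:cyl}]
Write $z=(x_3,\dots,x_k)$ and $P(y,z)=\sum_ty_tx_{3,t}\cdots x_{k,t}$. Then $F_{k,n}=1$ exactly when $P(x_1,z)=P(x_2,z)$. Player $2$ knows the first value and player $1$ knows the second.

The public coins select a uniformly random $\F_2$-linear map $\F_q\to\F_2^2$. Player $2$ sends the image of the first value, and player $1$ announces whether the second value has the same image. Equal values are always accepted, and unequal values are accepted with probability $1/4$.

For the lower bound, fix any unused input bits and let $n$ be large. Put $D=qF_{k,n}$ and $L=(\frac12\log q)^{1/K}$. By Lemma \ref{lem:explicit}, $D$ is $\exp(-L^K)$-pseudorandom and $1/2\leq\E D\leq2$. Every cylinder intersection $C\subseteq F_{k,n}^{-1}(1)$ satisfies
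$$
\E1_C\leq2/q<q^{-1/2}=\exp(-L^K).
$$
Theorem \ref{thm:cyl} therefore gives $\E[D1_C]<e^{-L}$. At least $e^L/2$ such sets are needed to cover $F_{k,n}^{-1}(1)$, so $\mathsf N(F_{k,n})\geq L-1=\Omega_k(n^{1/K})$.
\end{proof}

It remains to prove Theorem \ref{thm:cyl}. The argument has three steps.

\medskip
\noindent\underline{Step 1 (Regularize)}: Show that a system on faces of size at most $k-2$ can be replaced by a regular one, with an exponentially small loss in the average of a prescribed function.

\medskip
\noindent\underline{Step 2 (Take marginals)}: Use Step 1 repeatedly to find a regular system on which the average of $D1_C$ cannot be increased appreciably. The marginals of $D1_C$ then extend it to the faces of size $k-1$.

\medskip
\noindent\underline{Step 3 (Count)}: Apply Proposition \ref{prop:count} to the extended system, most of whose mass lies on $C$.

\medskip
Step 1 is an induction over faces, and its inductive step uses the same two lemmas as Step 2.

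\subsection{Regularizing the lower faces}

Throughout this subsection, $D$ is $e^{-M_0}$-pseudorandom and $\rho=1+D$. Let $\Delta_j=\{S_1,\dots,S_j\}$ and $\ell=m-k$, so that $\Delta_\ell$ consists of the faces of size at most $k-2$.

Let $w$ be a bounded system on $\Delta_j$, where $j\leq\ell$. Then $\prod_T\max w_T\leq e^{mM_1}\E\bar w$. Apply Definition \ref{def:pseudo} to the functions $w_T/\max w_T$. For every $[0,1]$-valued function $f$ of at most $k-1$ coordinates, we obtain
\begin{equation}\label{eq:majorant}
\E[\rho f\bar w]\leq2\,\E[f\bar w]+e^{-M_1^2}\,\E\bar w.
\end{equation}
In particular, $\av{\rho}{w}\leq3$. Define
$$
\eta_j=\exp(-M_{j+1}^2)\quad\text{and}\quad G_{j,i}=M_{i+1}^{\,2m+3+3(j-i)}\quad(1\leq i\leq j).
$$

\begin{proposition}\label{prop:reg}
Let $0\leq j\leq\ell$ and $\e>0$, and let $M$ be sufficiently large. Suppose $w$ is a system on $\Delta_j$ with $\osc(w_{S_i})+G_{j,i}\leq M_i$ for all $i\leq j$, and $\sigma:X\to\mathbb R$ satisfies $|\sigma|\leq\rho$. Then there is an $\e$-regular system $\nu$ on $\Delta_j$ such that
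$$
\av{\sigma}{\nu}\geq\av{\sigma}{w}-\eta_j
$$
and $\osc(\nu_{S_i})\leq\osc(w_{S_i})+G_{j,i}$ for all $i\leq j$.
\end{proposition}

The oscillations grow additively, so the proposition can be applied polynomially many times. Allowing $\sigma$ to take both signs is what makes the induction work.

For the next two lemmas and the proof of the proposition, we take $\e$ so small that $e^{m\e}\leq2$ and every $\e$-regular system satisfies $1/2\leq\E\bar\nu\leq2$. We then choose $\e'\leq\e/(4m)$ so that every $\e'$-regular system satisfies $\E\bar\nu\geq e^{-\e/16}$. Both choices are possible by Lemma \ref{lem:config} and Proposition \ref{prop:count}.

\begin{lemma}\label{lem:increment}
Assume Proposition \ref{prop:reg} holds for a given $j\leq\ell$. Let $w$ be a system on $\Delta_j$ with $\osc(w_{S_i})+G_{j+1,i}\leq M_i$ for all $i\leq j$. Let $\Sigma$ be a finite family of functions bounded in absolute value by $\rho$. Suppose that
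$$
\max_{\sigma\in\Sigma}\av{\sigma}{w}\geq4v_0,\quad\text{where } v_0\geq e^{-3M_{j+1}}.
$$
Then there are an $\e'$-regular system $\pi$ on $\Delta_j$ and a function $\sigma\in\Sigma$ with the following properties.
\begin{enumerate}[(i)]
\item $\osc(\pi_{S_i})\leq\osc(w_{S_i})+G_{j+1,i}$ for all $i\leq j$.
\item The function $\sigma$ maximizes $\E[\sigma\bar\pi]$ over $\Sigma$, and $v:=\E[\sigma\bar\pi]\geq v_0$.
\item $\av{\sigma}{\pi\phi}\leq e^{\e/4}v$ for every system $\phi$ on $\Delta_j$ with $\osc(\phi_T)\leq N_T^{2m+3}$ for all $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V(\pi)=\max_{\sigma\in\Sigma}\E[\sigma\bar\pi]$, and note that $\eta_j\leq\e v_0/16$. We always apply Proposition \ref{prop:reg} with accuracy $\e'$. One application to $w$ gives a regular system $\pi^0$ with
$$
V(\pi^0)\geq(4v_0-\eta_j)/2\geq v_0.
$$

Given $\pi^t$, choose $\sigma$ attaining $V(\pi^t)$. If (iii) holds, stop. Otherwise, let $\phi$ violate (iii), and apply the proposition to $\pi^t\phi$ and $\sigma$. The resulting system $\pi^{t+1}$ satisfies
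$$
V(\pi^{t+1})\geq e^{-\e/16}\big(e^{\e/4}V(\pi^t)-\eta_j\big)\geq e^{\e/8}V(\pi^t).
$$
By \eqref{eq:majorant}, $V(\pi^t)\leq6$. So any index $t$ that is reached satisfies
$$
t\leq8(3M_{j+1}+2)/\e\leq M_{j+1}^2-2.
$$

Each application, together with the preceding multiplication by $\phi$, increases the oscillation at $S_i$ by at most $2G_{j,i}$. Over at most $M_{j+1}^2$ applications, these allowances total at most
$$
2M_{j+1}^2G_{j,i}\leq M_{i+1}^3G_{j,i}=G_{j+1,i}.
$$
Thus the hypothesis of the proposition holds at every application. The process stops, and its last system satisfies (i)--(iii).
\end{proof}

The second lemma turns property (iii) into a regular weight on a new face.

\begin{lemma}\label{lem:extend}
Let $\pi$ be $\e'$-regular on $\Delta_j$, where $j\leq\ell$. Let $S\notin\Delta_j$ be such that $\Delta_j\cup\{S\}$ is a complex. Suppose that $|\sigma|\leq\rho$, that the marginal $p=\E[\sigma\bar\pi\mid x_S]$ is nonnegative, and that $v:=\E p\geq e^{-3M_S}$. Suppose also that $\pi,\sigma,v$ satisfy Lemma \ref{lem:increment}(iii). Define
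$$
u=\frac1v\min\Big\{\frac{p}{\pi_{<S}},\,8\Big\}.
$$
Then, for any $0<\tau\leq\e/2$, adjoining the weight $u+\tau$ to $\pi$ gives a system satisfying (a) and (b) of Definition \ref{def:regular} at $S$, with parameter $\e$.
\end{lemma}

\begin{proof}
Let $\phi$ be a test function for $S$. We first show that
\begin{equation}\label{eq:local}
\E[\bar\pi\phi]\leq e^{m\e'}\,\E[\pi_{<S}\phi].
\end{equation}
Delete the faces $U\in\Delta_j$ with $U\not\subseteq S$, in reverse order of the list. When $U$ is deleted, it is maximal among the remaining faces. Fix the coordinates outside $U$. Apart from $\pi_U\pi_{<U}$, each factor then depends only on $x_T$, where $T\subsetneq U$ is the intersection of its index set with $U$.

Consider the factors belonging to a nonempty $T$. One may be $\phi_T$, which has oscillation at most $c_SN_T^{2m+2}$. There are at most $2m$ others. Each is indexed by a set $T'\supsetneq T$ and has oscillation at most $M_{T'}\leq N_T$. Since $U$ precedes $S$, we have $c_U\geq c_S+1$, so the total is at most $c_UN_T^{2m+2}$. Up to a positive constant, these factors therefore form a test function for $U$. Each deletion costs at most $e^{\e'}$, which proves \eqref{eq:local}.

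Extend the factors of $\phi$ by weights equal to $1$ to get a system on $\Delta_j$. By (iii) and \eqref{eq:local},
$$
\E[u\pi_{<S}\phi]\leq\frac{\E[\sigma\bar\pi\phi]}{v}\leq e^{\e/4}\,\E[\bar\pi\phi]\leq e^{\e/2}\,\E[\pi_{<S}\phi].
$$
As $e^{\e/2}+\tau\leq e^\e$, condition (a) follows.

For (b), we bound the mass lost by truncation. Define $\xi$ on $X_S$ by $\E[\bar\pi\mid x_S]=\pi_{<S}\xi$, and put $Q=M_S^2$. Then $\E[\pi_{<S}\xi^Q]$ is the count of the configuration formed from $Q$ copies of $\Delta_j$ by identifying corresponding vertices with types in $S$. This configuration has at most $mQ$ faces. A face of type $T$ with positive degree has $|T|<|S|$, so its degree is at most $mN_T^2$. By Lemma \ref{lem:config},
$$
\E[\pi_{<S}\xi^Q]\leq e^{m\e'Q}\leq2^Q.
$$
Let $Y=\{x_S:p>8\pi_{<S}\}$. Using $|\sigma|\leq\rho$, inequality \eqref{eq:majorant} and $\xi-4\leq4(\xi/4)^Q$, we get
\begin{align*}
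\E[(p-8\pi_{<S})1_Y]&\leq2\,\E[\pi_{<S}(\xi-4)1_Y]+2e^{-M_1^2}\\
&\leq8\cdot4^{-Q}\,\E[\pi_{<S}\xi^Q]+2e^{-M_1^2}\leq10\cdot2^{-Q}.
\end{align*}
Hence $\E[u\pi_{<S}]\geq1-10\cdot2^{-M_S^2}e^{3M_S}\geq e^{-\e}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
We use induction on $j$, proving the statement for all $\e$ at each stage. For $j=0$, take the empty system. Suppose the proposition holds for some $j<\ell$, and let $w$ and $\sigma$ satisfy its hypotheses for $j+1$.

Put $S=S_{j+1}$ and $\eta=\eta_{j+1}$. Rescale $w_S$ to have maximum $1$, and let $w'$ be the restriction of $w$ to $\Delta_j$. Define
$$
\sigma'=\tfrac15\big(\sigma-\av{\sigma}{w}+\eta/2\big).
$$
Since $|\av{\sigma}{w}|\leq3$ and $\rho\geq1$, we have $|\sigma'|\leq\rho$. Also $\av{\sigma'}{w}=\eta/10$, so
$$
\av{\sigma'w_S}{w'}=\frac{\eta}{10}\av{w_S}{w'}\geq4v_0,\quad\text{where }v_0=\frac{\eta}{40}e^{-\osc(w_S)}\geq e^{-3M_S}.
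$$

The function $w_S$ is a convex combination of indicator functions. We may therefore apply Lemma \ref{lem:increment} to $w'$ and the family $\Sigma=\{\sigma'1_Y:Y\subseteq X_S\}$. Let $\pi$ and $\sigma'1_Y$ be its output. Since $Y$ is a maximizer, $\E[\sigma'\bar\pi\mid x_S]$ is nonnegative on $Y$. Thus the marginal $p=\E[\sigma'1_Y\bar\pi\mid x_S]$ is nonnegative.

Apply Lemma \ref{lem:extend} to $\sigma'1_Y$ with $\tau=\eta/200$, and let $\nu$ be the extension of $\pi$ by $\nu_S=u+\tau$. Then
$$
\osc(\nu_S)\leq\log\frac{9}{v_0\tau}=\osc(w_S)+2M_{j+2}^2+\log72000\leq\osc(w_S)+G_{j+1,j+1}.
$$
Lemma \ref{lem:increment}(i) gives the oscillation bounds at the other faces. So $\nu$ is bounded, and hence $\e$-regular.

The function $u$ vanishes wherever $p$ does, so $\E[\sigma'\bar\pi u]=\E[pu]\geq0$. It follows that
$$
\E[\sigma'\bar\nu]\geq-\tau\,\E[\rho\bar\pi]\geq-6\tau.
$$
Since $\E\bar\nu\geq1/2$, we conclude that
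$$
\av{\sigma}{\nu}=\av{\sigma}{w}-\frac\eta2+5\av{\sigma'}{\nu}\geq\av{\sigma}{w}-\frac\eta2-60\tau\geq\av{\sigma}{w}-\eta.
$$
This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cyl}}

Fix $\e,\e'$ as in the previous subsection, depending only on $k$, and put $\tau=\min\{\e/2,\,1/(8m)\}$. Let $L$ be large, and let $M$ be the least even integer with $M\geq2L$. By \eqref{eq:M0}, $D$ is $e^{-M_0}$-pseudorandom.

Apply Lemma \ref{lem:increment} with $j=\ell$, all weights of $w$ equal to $1$, and
$$
\Sigma=\{D1_C\},\qquad v_0=e^{-L}/4\geq e^{-3M}.
$$
The oscillation hypothesis holds because $G_{\ell+1,i}\leq M_{i+1}^{5m}=M_i$. We obtain an $\e'$-regular system $\pi$ on $\Delta_\ell$.

All marginals of $D1_C\bar\pi$ are nonnegative. For each set $S$ of size $k-1$, Lemma \ref{lem:extend} therefore gives a function $u_S:X_S\to[0,8/v_0]$. Extend $\pi$ by all $k$ weights $\nu_S=u_S+\tau$. Their oscillations are at most
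$$
\log\frac9{v_0\tau}=L+\log\frac{36}\tau\leq M.
$$
Conditions (a) and (b) at one of these faces do not involve the others. So the extended system $\nu$ is $\e$-regular. By Proposition \ref{prop:count} and our choice of $\e$, we have $\E\bar\nu\geq1/2$. Lemma \ref{lem:floor} now gives
\begin{equation}\label{eq:final}
\E\Big[\bar\pi\prod_{|S|=k-1}u_S\Big]\geq\frac12-2m\tau\geq\frac14.
\end{equation}

If $u_S(x_S)>0$, then $x_S$ is the projection of a point of $C$. If this holds for all $k$ sets $S$, then $x\in C$, because $C$ is a cylinder intersection. So the integrand in \eqref{eq:final} vanishes outside $C$. By \eqref{eq:sup}, it is at most $e^{2mM_1}$ everywhere. Therefore
$$
\E1_C\geq\tfrac14e^{-2mM_1}\geq e^{-M_0}\geq\exp(-L^K),
$$
as required. \qed

\appendix

\section{}

We prove Lemma \ref{lem:explicit} by the Cauchy--Schwarz argument for the generalized inner product, which goes back to \cite{BNS}.

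\begin{proof}[Proof of Lemma \ref{lem:explicit}]
Let $\chi:\F_q\to\{\pm1\}$ be a nontrivial additive character. With $P$ and $z$ as in the proof of Theorem \ref{thm:main},
$$
qF_{k,n}(x)-1=\sum_{\lambda\in\F_q\setminus\{0\}}\chi(\lambda P(x_1,z))\,\chi(\lambda P(x_2,z)).
$$
Let $f$ and $(f_T)$ be as in Definition \ref{def:pseudo}. Interchanging $x_1$ and $x_2$ if necessary, we may assume that $f$ is independent of some coordinate other than $x_2$.

Fix $\lambda\neq0$ and $x_2$. Put $r=k-1$, and call the remaining variables $y=(y_1,\dots,y_r)$. The corresponding term of the correlation has the form
$$
\beta=\E_y\Big[\chi(\lambda P(y))\prod_{i=1}^rg_i(y)\Big],
$$
where $|g_i|\leq1$ and $g_i$ does not depend on $y_i$. Indeed, $\chi(\lambda P(x_2,z))$ omits $x_1$, the function $f$ omits one of the $y_i$, and each $f_T$ involves at most $r-1$ of them.

Apply the Cauchy--Schwarz inequality once for each $i$, duplicating $y_i$ and removing $g_i$. Since $P$ is multilinear and the characteristic is $2$, this gives
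$$
|\beta|^{2^r}\leq\E_{y^0,y^1}\prod_{\omega\in\{0,1\}^r}\chi\big(\lambda P(y_1^{\omega_1},\dots,y_r^{\omega_r})\big)=\E_{y^0,y^1}\,\chi\big(\lambda P(y^0+y^1)\big).
$$
The last expression equals $\E_y\,\chi(\lambda P(y))$. Averaging first over $y_1$ shows that it is the probability that $y_{2,t}\cdots y_{r,t}=0$ for all $t\in[d]$. This probability is at most $(k/q)^d$.

As $d=4\cdot2^r$, we get $|\beta|\leq(k/q)^4$. Averaging over $x_2$ and summing over $\lambda$ bounds the correlation by $k^4/q^3\leq1/q$.
\end{proof}

\end{document}
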